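\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{conv}[theorem]{Convention}
\newtheorem{openproblem}[theorem]{Open Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\V}{\mathcal V}
\newcommand{\La}{\Lambda}
\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\curl}{curl}

\title[Beyond Hopf's bound]{Beyond Hopf's exponential bound for plane viscous flows with inflow or past an obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

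\begin{abstract}
We study the two-dimensional Navier--Stokes equations driven by inflow and outflow, or by a uniform stream past an obstacle. For general data, the known long-time estimates rest on Hopf's construction of 1941 and have the form $\exp(CR)$, where $R$ is the Reynolds number. We show that this growth never occurs: in every smooth geometry with zero flux through each boundary component, the mean dissipation is at most $\exp(C\sqrt R)$. The same bound follows for the size and dimension of the global attractor in a bounded domain and for the mean drag of an arbitrary obstacle. We also prove that, outside a degenerate case, no choice of background flow yields a bound below $\exp(cR)$. The improvement comes from a non-quadratic functional of the coarse-grained vorticity, averaged over the coarse-graining scale. Whether a polynomial bound holds remains open.
\end{abstract}
\maketitle

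\textbf{MSC [2020] 35Q30, 35B41, 35B45, 76D05}

\section{Introduction}

A viscous fluid driven through its boundary receives energy at a rate that depends on the unknown flow. Bounding its energy and dissipation for large times in terms of the Reynolds number $R$ alone is a classical problem \cite{Leray,Hopf,Howard,DC,Temam}. Its basic tool goes back to Leray \cite{Leray} and Hopf \cite{Hopf}. One subtracts from the velocity a solenoidal extension of the boundary data, the \emph{background flow}, whose strain is so weak that viscosity dominates the production of energy. Hopf constructed such an extension whenever the flux through each boundary component vanishes; this restriction cannot be dropped in general \cite{Takeshita}. His extension varies on a scale that is exponentially small in $R$, and the resulting bounds have the form $\exp(CR)$.

When the boundary velocity is tangential, a layer of thickness $R^{-1}$ suffices. Doering and Constantin \cite{DC} obtained in this way a bound with Kolmogorov's scaling for shear flow, and Wang \cite{Wang} treated general domains. For tangential data in the plane, the exponential estimate of the attractor dimension was replaced by a polynomial one in \cite{MW}, see also \cite{BPS}. Polynomial bounds are also known for a flat shear layer with suction \cite{DSW} and for a flat plate aligned with the stream \cite{KG}. In all these cases the background flow can be taken free of strain away from the walls. This is impossible for general inflow and outflow, and for a uniform stream past a body of positive thickness. To our knowledge, Hopf's exponential has remained the best bound valid for all time-dependent solutions of these problems, even for plane flow past a disc.

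The background method amounts to the use of a quadratic auxiliary functional \cite{Cher,FAW}, and it is dual to a relaxed problem that retains only the mean balances of momentum and energy \cite{Kerswell}. Non-quadratic functionals were proposed as a way to go further in \cite{CGHP,Cher}. For convection at infinite Prandtl number, Nobili and Otto \cite{NO} proved that the method misses the bound of \cite{OS} by a logarithmic factor.

In this paper, we ask whether Hopf's exponential reflects the dynamics or only the method, and we answer this question in two dimensions. All solutions obey a bound of the form
\[
\exp(C\sqrt R),
\]
whereas the background method cannot give less than $\exp(cR)$. We stress that the new bound is still far above the power law expected on physical grounds. We do not obtain a polynomial bound, and we prove nothing in three dimensions.

Our starting point is that, in the plane, the production of energy is a flux of vorticity away from the wall. The fluid is slow near the wall, so the vorticity that carries this flux must be intense there. It then has to be diluted before it reaches the bulk. Dilution requires mixing, and mixing by a Sobolev velocity field is at most exponentially fast. The last fact belongs to the quantitative theory that grew out of the work of DiPerna and Lions \cite{DL}, see \cite{CDL,Leger,BN}, and see \cite{Eyink} for the relevance of \cite{DL} to the enstrophy cascade. The closest precedents of our argument are the estimates of Huysmans and Said \cite{HS}, who integrate the DiPerna--Lions commutator over the mollification scale, and of Bru\'e, Colombo, De Philippis and Johansson \cite{BCDJ}, who use the heat flow and quantitative differentiation. We need a version adapted to entropies of $L\log L$ type, and we prove it in full.

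In Section \ref{s:frame}, we describe a setting that covers bounded and exterior domains at once, and we recall Hopf's argument. In Section \ref{s:ren}, we show that on time intervals the production is smaller by one further logarithm than this argument suggests (Theorem \ref{t:prod}). Section \ref{s:diss} contains the resulting bound on the dissipation (Theorem \ref{t:main}). In Section \ref{s:app}, we deduce the estimates for the attractor and for the drag. In Section \ref{s:back}, we prove that Hopf's rate is optimal within the background method (Theorem \ref{t:back}). Appendix \ref{a:comm} is devoted to the commutator estimate, and Appendix \ref{a:open} lists some questions that we leave open.

\subsection*{Notation}
We write $\|\cdot\|_p$ for the $L^p$ norm and $\|\cdot\|:=\|\cdot\|_2$. We set $x^\perp:=(-x_2,x_1)$, $\nabla^\perp:=(-\p_2,\p_1)$ and $\curl v:=\p_1v_2-\p_2v_1$. The distance to $\p\Omega$ is denoted by $d$, and the unit normal pointing into $\Omega$ by $n$. We fix a disc $B$, centred at the origin, that contains the unit neighborhood of $\p\Omega$, and a smaller disc $B_0\subset B\setminus\overline\Omega$. The symbol $\V$ stands for the space of solenoidal fields in $H^1_0(\Omega;\R^2)$, always extended by zero to $\R^2$. For a kernel $k$ we put $k^{(r)}:=r^{-2}k(\cdot/r)$. Finally, we fix a radial function $\eta\in C^\infty_c(\{|x|<1\})$ with $\|\eta\|=1$ and let $\sigma:=\eta^2$.

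\section{Basic framework}\label{s:frame}

We use units in which the viscosity equals one, so the Reynolds number is the amplitude of the data.

\begin{setting}\label{set}
Let
\begin{enumerate}
\item $\Omega\subset\R^2$ be a smooth connected domain, either bounded or exterior, with non-empty compact boundary,
\item $b:=b_\infty+\nabla^\perp\psi$, where $b_\infty\in\R^2$ and $\psi\in C_c^\infty(\R^2)$,
\item $R\ge1$.
\end{enumerate}
We consider the problem
\begin{equation}\label{ns}
\p_tu+(u\cdot\nabla)u+\nabla p=\Delta u\quad\text{in }(0,\infty)\times\Omega,\qquad u(t)-Rb\in\V .
\end{equation}
\end{setting}

The last condition encodes incompressibility, the boundary values and, in the exterior case, the velocity at infinity.

\begin{definition}[Solutions]
A \emph{solution} of \eqref{ns} is a classical solution, smooth in $(0,\infty)\times\Omega$, such that $u-Rb\in C((0,\infty);\V\cap H^2(\Omega))\cap C^1((0,\infty);L^2(\Omega))$.
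\end{definition}

\begin{remark}
This is no restriction. If $u(0)-Rb$ lies in the $L^2$ closure of $\V$, there is a unique global Leray--Hopf solution, and it has this regularity for $t>0$, cf. \cite{Lad,Temam}.
\end{remark}

Every $v\in\V$ vanishes on $\p\Omega$ and on $B_0$, and satisfies $\|\curl v\|=\|\nabla v\|$. The inequalities of Hardy, Poincar\'e and Ladyzhenskaya give
\begin{gather}
\|v/d\|_{L^2(\Omega\cap B)}\le C\|\nabla v\|,\qquad \|v\|_{L^2(|x|<L)}\le CL^2\|\nabla v\|\quad(L\ge1),\label{hardy}\\
\|v\|^2_{L^4(B)}\le C\|v\|_{L^2(B)}\|\nabla v\|.\label{lad}
\end{gather}

\begin{conv}[Parameters]\label{conv}
The letter $\ell$ denotes a parameter such that
\[
\ell\ge\ell_0,\qquad \ell^2\ge R,
\]
and $\La:=\ee^\ell$. The constants $C$, $c$ and $\ell_0$ depend only on $\Omega$, $\psi$ and $b_\infty$. In particular, they do not depend on $R$, $\ell$, the solution or the time interval. We take $\ell_0$ large and use without comment that a fixed positive power of $\La$ dominates $C\ell^4$. We make no effort to optimize the powers of $\La$.
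\end{conv}

\begin{conv}[Cut-offs]
Fix a smooth nonincreasing function $\beta$ with $\beta=1$ on $(-\infty,0]$, $\beta=0$ on $[1,\infty)$ and $|\beta'|\le2$. For $k\in\mathbb Z$ let $c_k(s):=\beta(\ell^{-1}\log s-k)$. Then $c_k=1$ on $[0,\La^k]$, $c_k=0$ on $[\La^{k+1},\infty)$, and
\begin{equation}\label{cut}
|sc_k'(s)|\le2/\ell,\qquad |s^2c_k''(s)|\le C/\ell .
\end{equation}
\end{conv}

Hopf's extension is the field
\[
a:=R(b_\infty+\nabla^\perp\Psi),\qquad \Psi:=\psi\,c_{-3}(d).
\]
Note that $a-Rb\in\V$, that $\Psi$ and $\nabla a$ are supported in $\{d\le\La^{-2}\}$, and that
\begin{equation}\label{abound}
|\nabla\Psi|\le C\min\{(\ell d)^{-1},\La^3\},\qquad |a|\le\La^4,\qquad|\nabla a|\le\La^7 .
\end{equation}
Given a solution $u$, we write
\[
v:=u-a,\qquad\omega:=\curl u,\qquad D:=\|\nabla v\|^2,\qquad y:=\sqrt D+\La^{207},
\]
so that $\|\omega\|\le y$. The vorticity satisfies
\begin{equation}\label{vort}
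\p_t\omega+u\cdot\nabla\omega=\Delta\omega\quad\text{in }\Omega .
\end{equation}
Testing \eqref{ns} by $v$, we find
\begin{equation}\label{en0}
\frac12\frac d{dt}\|v\|^2=-\|\nabla v\|^2-\int_\Omega(v\cdot\nabla)a\cdot v-\int_\Omega\big[\nabla a:\nabla v+(a\cdot\nabla)a\cdot v\big].
\end{equation}
Since $(v\cdot\nabla)v=(\curl v)v^\perp+\frac12\nabla|v|^2$, an integration by parts shows that
\[
-\int_\Omega(v\cdot\nabla)a\cdot v=R\int_\Omega(\omega-\curl a)\,v\cdot\nabla\Psi .
\]
We therefore define the \emph{production} by
\[
P:=\int_\Omega\omega\,v\cdot\nabla\Psi .
\]
By \eqref{hardy}, \eqref{abound} and \eqref{en0},
\begin{equation}\label{en}
\frac12\frac d{dt}\|v\|^2+D\le RP+\La^{12}\sqrt D,\qquad |P|\le\frac C\ell\,y^2 .
\end{equation}
In particular,
\begin{equation}\label{crude}
\frac d{dt}\|v\|^2\le CRy^2 .
\end{equation}

\begin{remark}[Hopf's bound]
If $\ell$ is a large multiple of $R$, the production in \eqref{en} is absorbed by $D$, up to a power of $\La$. This gives the classical bound $\exp(CR)$. Our goal is to replace the factor $\ell^{-1}$ by $\ell^{-2}$ after integration in time.
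\end{remark}

\section{Renormalization}\label{s:ren}

We coarse-grain with the kernel
\[
\rho:=\kappa*\Gamma,\qquad \kappa(x):=\frac1{2\pi}\ee^{-|x|},\qquad\Gamma(x):=\frac1{2\pi}\ee^{-|x|^2/2}.
\]
It is radial, has unit mass and is comparable to $\kappa$. Moreover, $|\nabla\rho|\le\rho$ and $|\nabla^j\rho|\le C_j\rho$. We write
\[
f_r:=\rho^{(r)}*f,\qquad\tau_r(f):=(vf)_r-v_rf_r .
\]
The first lemma, proved in Appendix \ref{a:comm}, says that the transfer of an $L\log L$ entropy across the scale $r$ is integrable with respect to $dr/r$.

\begin{lemma}[Commutator]\label{l:comm}
Let $v\in H^1(\R^2;\R^2)$, and let $w,z$ be bounded compactly supported functions with $|w|\le z$. Set
\[
\Pi(r):=\int_{\R^2}\frac{(|\nabla w_r|+|\nabla z_r|)\,(|\tau_r(w)|+|\tau_r(z)|)}{z_r}\,dx,
\]
with $\Pi:=0$ if $z=0$. Then $\int_0^\infty\Pi(r)\,\frac{dr}r\le C\|\nabla v\|\,\|z\|$.
\end{lemma}

We will also need a threshold $M$ that separates intense vorticity from moderate vorticity. It has to follow the amplitude of the flow, which may be very intermittent in time.

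\begin{lemma}[Threshold]\label{l:thr}
Let $u$ be a solution and $0<t_0<t_1$. There is a positive Lipschitz function $M$ on $[t_0,t_1]$ such that
\begin{gather}
|M'|\le\La^{-1}M^2,\label{M1}\\
\|v\|_{L^2(B)}\le\La^{-4}y+\La^{-8}M,\label{M2}\\
\int_{t_0}^{t_1}M^2\,dt\le\La^{80}\int_{t_0}^{t_1}y^2\,dt.\label{M3}
\end{gather}
\end{lemma}

\begin{proof}
Put $s:=\La^{-17}$ and
\[
E:=\{x\in\Omega:\ d(x)>2s,\ |x|<1/s\},\qquad g(t):=\|\sigma^{(s)}*\curl v(t)\|_{L^2(E)}\le y(t).
\]
We first claim that
\begin{equation}\label{vg}
\|v\|_{L^2(B)}\le Cs^{1/4}y+Cg .
\end{equation}
Let $f$ be a vector field supported in $B$ with $\|f\|\le1$. Subtracting a constant vector on $B_0$, where $v=0$, we may assume that $\int f=0$ and $\|f\|\le C$. Then $\phi:=-\curl\Delta^{-1}f$ satisfies $\|\phi\|_{H^1(\R^2)}\le C$, and $|\phi(x)|\le C|x|^{-2}$ outside $2B$. Since $\Delta v=\nabla^\perp\curl v$ on $\R^2$,
\[
\int v\cdot f=\int\phi\,\curl v=\int(\phi-\sigma^{(s)}*\phi)\curl v+\int\phi\;\sigma^{(s)}*\curl v .
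\]
The first integral on the right is at most $Csy$. In the second one, the set $E$ contributes at most $Cg$. The rest of the support of the integrand lies in $\{d\le2s\}\cup\{|x|\ge1/s\}$, where the $L^2$ norm of $\phi$ is at most $Cs^{1/4}\|\phi\|_4+Cs$. This proves \eqref{vg}.

Next, \eqref{vort} shows that, on $E$,
\[
\p_t(\sigma^{(s)}*\curl v)=\Delta\sigma^{(s)}*\omega-\di\big(\sigma^{(s)}*(u\omega)\big).
\]
We have $\|\Delta\sigma^{(s)}\|_1+\|\nabla\sigma^{(s)}\|\le Cs^{-2}$. By \eqref{hardy} and \eqref{abound}, the $L^1$ norm of $u\omega$ on $\Omega\cap\{|x|<2/s\}$ is at most $Cs^{-2}y^2$. Young's inequality gives $|g'|\le Cs^{-4}y^2$. Thus $G:=\La^9(1+g)$ satisfies
\[
\|v\|_{L^2(B)}\le\La^{-4}y+\La^{-8}G,\qquad G\le2\La^9y,\qquad|G'|\le C\La^{77}y^2 .
\]

Define $M$ by
\[
\frac1{M(t)}:=\min_{t'\in[t_0,t_1]}\Big(\frac1{G(t')}+\frac{|t-t'|}\La\Big).
\]
Then $1/M$ is $\La^{-1}$-Lipschitz and $M\ge G$, which yields \eqref{M1} and \eqref{M2}. Let $J$ be a component of $\{M>G\}$. For $t\in J$, the minimum is attained at an endpoint of $J$ at which $M=G$. Hence $J$ splits into at most two intervals, on each of which $M$ decreases away from such an endpoint at the rate $\La^{-1}M^2$. On each of them $G$ starts from the same value as $M$ and stays below it, so the variation of $G$ is at least that of $M$. Consequently, $\int_JM^2=\La\int_J|M'|\le\La\int_J|G'|$, and
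\[
\int_{t_0}^{t_1}M^2\le\int_{t_0}^{t_1}\big(G^2+\La|G'|\big)\le\La^{80}\int_{t_0}^{t_1}y^2 .\qedhere
\]
\end{proof}

\begin{theorem}[Production]\label{t:prod}
Let $u$ be a solution and let $\ell$ be as in Convention \ref{conv}. Then, for all $0<t_0<t_1$,
\begin{equation}\label{prod}
\int_{t_0}^{t_1}P\,dt\le\frac C{\ell^2}\int_{t_0}^{t_1}y^2\,dt+C\big(y(t_0)+y(t_1)\big).
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: localization.} Define in $\Omega$
\[
\chi:=1-c_{-101}(d),\qquad\Theta:=\chi\Psi,\qquad\Xi:=(1+\|\psi\|_\infty)\big(c_{-2}(d)-c_{-102}(d)\big).
\]
The functions $\Theta$ and $\Xi$ are smooth and compactly supported in $\Omega\cap B$. The support of $\Theta$ lies in $\{\La^{-101}\le d\le\La^{-2}\}$, where $\Xi=1+\|\psi\|_\infty$. Moreover, $|\nabla\Xi|\le C/(\ell d)$. Set
\[
w:=\Theta\,\omega,\qquad z:=\Xi\,|\omega|,
\]
extended by zero. Then $|w|\le z$ and $\|z\|_1+\|z\|\le Cy$.

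Let $\mathcal L:=\Delta-a\cdot\nabla$. By \eqref{vort} and Kato's inequality $\operatorname{sgn}(\omega)\Delta\omega\le\Delta|\omega|$,
\begin{align*}
\p_tw+\di(vw)&=\omega\,v\cdot\nabla\Theta+\Theta\,\mathcal L\omega,\\
\p_tz+\di(vz)&\le|\omega|\,v\cdot\nabla\Xi+\Xi\,\mathcal L|\omega|
\end{align*}
in the sense of distributions on $(t_0,t_1)\times\R^2$. Fix a scale
\begin{equation}\label{range}
\La^{-103}\le r\le\La^{-102}.
\end{equation}
Since $w$ and $z$ are Lipschitz in $(t,x)$, we obtain for a.e.\ $t$
\begin{align}
\p_tw_r+v_r\cdot\nabla w_r+\di\tau_r(w)&=(\omega\,v\cdot\nabla\Theta)_r+(\Theta\,\mathcal L\omega)_r,\label{wr}\\
\p_tz_r+v_r\cdot\nabla z_r+\di\tau_r(z)&\le(|\omega|\,v\cdot\nabla\Xi)_r+(\Xi\,\mathcal L|\omega|)_r.\label{zr}
\end{align}
All the terms decay exponentially in $x$. The derivatives of $\Theta$ and $\Xi$ of order $j\le2$ are bounded by $Cr^{-j}$. Moving $\mathcal L$ onto the cut-offs and the kernel, we get
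\begin{equation}\label{visc}
\|(\Theta\,\mathcal L\omega)_r\|_1+\|(\Xi\,\mathcal L|\omega|)_r\|_1\le C(r^{-2}+\La^4r^{-1})\,y\le C\La^{206}y\le C\La^{-1}y^2 .
\end{equation}

\emph{Step 2: the functional.} Let $M$ be given by Lemma \ref{l:thr}. For $|\mathsf w|\le\mathsf z$ put
\[
H(t,\mathsf w,\mathsf z):=\mathsf w\,c_0\Big(\frac{\mathsf z}{M(t)}\Big)-\frac2\ell\,\mathsf z .
\]
It follows from \eqref{cut} and \eqref{M1} that
\begin{equation}\label{H}
|H|\le2\mathsf z,\quad 0\le H_{\mathsf w}\le1,\quad-\frac4\ell\le H_{\mathsf z}\le0,\quad|\nabla^2_{\mathsf w,\mathsf z}H|\le\frac C{\ell\,\mathsf z},\quad|\p_tH|\le\frac{\mathsf z^2}\La .
\end{equation}
We introduce
\[
V(t,r):=\int_{\R^2}H(t,w_r,z_r)\,dx,\qquad m:=H_{\mathsf w}(t,w_r,z_r)=c_0(z_r/M),
\]
and note that $|V|\le Cy$. Multiply \eqref{wr} by $H_{\mathsf w}$ and \eqref{zr} by $H_{\mathsf z}\le0$, add, and integrate in $x$. The transport terms cancel because $\di v_r=0$. After an integration by parts, the terms containing $\tau_r$ are bounded by $C\ell^{-1}\Pi(r)$, with $\Pi$ as in Lemma \ref{l:comm}. By Hardy's inequality,
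\[
\Big|\int H_{\mathsf z}\,(|\omega|\,v\cdot\nabla\Xi)_r\Big|\le\frac4\ell\cdot\frac C\ell\,y^2 .
\]
Taking \eqref{visc} and the last bound in \eqref{H} into account, we arrive at
\begin{equation}\label{dV}
\int m\,(\omega\,v\cdot\nabla\Theta)_r\le\p_tV+\frac C\ell\,\Pi(r)+\frac C{\ell^2}\,y^2 .
\end{equation}
Since $\nabla\Theta=\chi\nabla\Psi+\Psi\nabla\chi$, the left-hand side equals $I_1+I_2$, where
\[
I_1:=\int m_r\,\chi\,\omega\,v\cdot\nabla\Psi,\qquad I_2:=\int m\,(\omega\,\Psi\,v\cdot\nabla\chi)_r .
\]

\emph{Step 3: $I_1$ is close to $P$.} We have
\[
P-I_1=\int(1-\chi)\,\omega\,v\cdot\nabla\Psi+\int(1-m)_r\,\chi\,\omega\,v\cdot\nabla\Psi .
\]
The first integrand is supported in $\{d\le\La^{-100}\}$, where $\Psi=\psi$. By \eqref{hardy}, its integral is at most $C\La^{-100}y^2$ in absolute value. Denote the second integral by $I_3$. Since $1-m$ vanishes on $\{z_r\le M\}$, Chebyshev's inequality gives $\|1-m\|_4\le C(y/M)^{1/2}$. Using either $0\le m\le1$, or this bound and \eqref{lad}, we find
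\[
|I_3|\le C\La^3y\,\|v\|_{L^2(B)}\qquad\text{and}\qquad|I_3|\le C\La^3y^2\Big(\frac{\|v\|_{L^2(B)}}M\Big)^{1/2}.
\]
By \eqref{M2}, at each time $\|v\|_{L^2(B)}$ is at most $2\La^{-4}y$ or at most $2\La^{-8}M$. In both cases
\begin{equation}\label{I1}
|P-I_1|\le C\La^{-1}y^2 .
\end{equation}

\emph{Step 4: $I_2$ is small.} The function $h:=|\Psi\,v\cdot\nabla\chi|$ is supported in the strip $\{\La^{-101}\le d\le\La^{-100}\}$, whose area is at most $C\La^{-100}$. In this strip $|\omega|\le z$, $h\le C|v|/d$ and $|\nabla h|\le C\La^{101}(|\nabla v|+|v|/d)$. Hence
\[
\|h\|_1\le C\La^{-50}y,\qquad\|\nabla h\|\le C\La^{101}y .
\]
Furthermore,
\[
(zh)_r(x)-h(x)z_r(x)=\int\rho(\xi)\,z(x-r\xi)\big(h(x-r\xi)-h(x)\big)\,d\xi,
\]
and the $L^1$ norm of this expression is at most $Cr\|z\|\,\|\nabla h\|$. Since $mz_r\le\La M$, we conclude from \eqref{range} that
\begin{equation}\label{I2}
\begin{split}
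|I_2|\le\int m\,(zh)_r&\le\La M\|h\|_1+Cr\|z\|\,\|\nabla h\|\\
&\le C\La^{-49}My+C\La^{-1}y^2\le C\La^{-97}M^2+C\La^{-1}y^2 .
\end{split}
\end{equation}

\emph{Step 5: averaging over scales.} By \eqref{dV}, \eqref{I1} and \eqref{I2},
\[
P\le\p_tV+\frac C\ell\,\Pi(r)+\frac C{\ell^2}\,y^2+C\La^{-97}M^2 .
\]
The left-hand side does not depend on $r$. We integrate in time and then average over the range \eqref{range} with respect to the probability measure $dr/(\ell r)$. By Lemma \ref{l:comm}, the average of $\Pi$ is at most $C\ell^{-1}y^2$. The last term is controlled by \eqref{M3}, and $|V|\le Cy$. This proves \eqref{prod}.
\end{proof}

\begin{remark}
We use two scalars because the vorticity changes sign. The ratio $r|\nabla w_r|/|w_r|$ is unbounded, whereas $r|\nabla w_r|\le z_r$. The price is that $z$ is only a subsolution. The linear term in $H$ gives its defect the favorable sign.
\end{remark}

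\section{A subexponential bound on the dissipation}\label{s:diss}

In this section and the next one, we fix $\ell:=C_*\sqrt R$. Here $C_*\ge\ell_0$ is so large that the coefficient $C\ell^{-2}$ in \eqref{prod} is at most $1/(8R)$. We set
\[
K:=\La^{415}=\exp(415\,C_*\sqrt R).
\]

\begin{theorem}[Dissipation]\label{t:main}
In Setting \ref{set}, every solution satisfies
\begin{equation}\label{window}
\int_{t_0}^{t_1}D\,dt\le\|v(t_0)\|^2+D(t_0)+3K(1+t_1-t_0),\qquad0<t_0<t_1 .
\end{equation}
Consequently,
\begin{equation}\label{main}
\limsup_{T\to\infty}\frac1T\Big(\|u(T)-Rb\|^2+\int_1^T\|\nabla u\|^2\,dt\Big)\le\exp(C\sqrt R),
\end{equation}
where $C$ depends only on $\Omega$, $\psi$ and $b_\infty$.
\end{theorem}

\begin{proof}
Let $Y(t):=\int_{t_0}^tD$. We integrate the first inequality in \eqref{en} and apply Theorem \ref{t:prod}. Since $\frac18y^2\le\frac14D+\frac14\La^{414}$ and $\La^{12}\sqrt D\le\frac14D+\La^{24}$, we obtain
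\[
Y(t)\le\|v(t_0)\|^2+D(t_0)+K(1+t-t_0)+CR\sqrt{Y'(t)},\qquad t>t_0 .
\]
It remains to remove the last term. Put $A:=\|v(t_0)\|^2+D(t_0)+K(2+t_1-t_0)$ and suppose that $Y(t_1)>A$. Then $Y'\ge(CR)^{-2}(Y-A)^2$ on $[t_1,t_1+1]$. The positive function $1/(Y-A)$ thus decreases by at least $(CR)^{-2}$ on this interval, so $Y(t_1)-A\le(CR)^2\le K$. Hence $Y(t_1)\le A+K$ in any case, which gives \eqref{window}.

By \eqref{window}, the upper long-time average of $y^2$ is at most $CK$. Now \eqref{main} follows from \eqref{crude} and \eqref{abound}.
\end{proof}

\section{Applications to internal and external flows}\label{s:app}

We now specialize to the two problems described in the Introduction.

\subsection{Inflow and outflow}\label{s:in}
Let $\Omega$ be bounded, and prescribe $u=Ru_*$ on $\p\Omega$, where $u_*$ is smooth and has zero flux through each component of $\p\Omega$. This is Hopf's situation; a wind tunnel containing an obstacle is an example. The flux condition means that $u_*=\nabla^\perp\psi$ on $\p\Omega$ for some $\psi\in C_c^\infty(\R^2)$. So we are in Setting \ref{set} with $b_\infty=0$.

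We recall two standard facts \cite[Chapters III and VI]{Temam}. The problem has a global attractor $\mathcal A_R$, which is bounded in $H^1$ and consists of complete trajectories. The trace formula and the Lieb--Thirring inequality bound its fractal dimension by
\begin{equation}\label{dim}
\dim\mathcal A_R\le C(\Omega)\Big(1+\limsup_{T\to\infty}\ \sup_{u(0)\in\mathcal A_R}\frac1T\int_0^T\|\nabla u\|^2\,dt\Big)^{1/2}.
\end{equation}

\begin{corollary}
Every solution satisfies $\limsup_{t\to\infty}\|u(t)\|\le\exp(C\sqrt R)$. Moreover,
\[
\sup_{u\in\mathcal A_R}\|u\|+\dim\mathcal A_R\le\exp(C\sqrt R).
\]
\end{corollary}

\begin{proof}
By \eqref{window} and Poincar\'e's inequality, $\int_t^{t+s}D\le C_1D(t)+3K(1+s)$ for $s>0$, with $C_1=C_1(\Omega)$. Let $\lambda:=1/(2C_1)$ and
\[
F(t):=\int_0^\infty\ee^{-\lambda s}D(t+s)\,ds=\lambda\int_0^\infty\ee^{-\lambda s}\Big(\int_t^{t+s}D\Big)\,ds\le C_1D(t)+CK .
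\]
Then $F'=\lambda F-D\le-\lambda F+CK$, so $\limsup_{t\to\infty}F\le CK$. Along a complete trajectory in $\mathcal A_R$ the function $F$ is bounded, whence $F\le CK$ at all times. By \eqref{crude},
\[
\|v(t)\|^2\le\int_{t-1}^t\big(\|v\|^2+CRy^2\big)\le CR\big(F(t-1)+K\big).
\]
This proves both bounds on $\|u\|$. The bound on the dimension follows from \eqref{window} and \eqref{dim}.
\end{proof}

\subsection{Flow past an obstacle}\label{s:ex}
Let $\Omega$ be the exterior of one or several smooth bodies. We prescribe $u=0$ on $\p\Omega$ and the velocity $Re_1$ at infinity. This corresponds to $b_\infty=e_1$ and to any $\psi\in C^\infty_c(\R^2)$ that equals $x_2$ near the bodies. The drag is
\[
\mathcal F(t):=e_1\cdot\int_{\p\Omega}\big(\nabla u+(\nabla u)^\top-pI\big)n .
\]
Up to a normalization, the drag coefficient is $\mathcal F/R^2$.

\begin{corollary}
Every solution satisfies
\[
\limsup_{T\to\infty}\frac1T\int_1^T\mathcal F(t)\,dt\le\exp(C\sqrt R),
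\]
where $C$ depends only on the obstacle.
\end{corollary}

\begin{proof}
Testing \eqref{ns} by $u-Re_1$ gives
\[
R\mathcal F=\frac12\frac d{dt}\|u-Re_1\|^2_{L^2(\Omega)}+\frac12\|\nabla u+(\nabla u)^\top\|^2 .
\]
Since $b-e_1\in L^2$, it suffices to integrate in time and use \eqref{main}.
\end{proof}

\section{The background method: revisiting Hopf's extension}\label{s:back}

One may wonder whether Theorem \ref{t:main} could be obtained from a better extension of the data. We show that it could not. In this section $a$ is no longer Hopf's particular field.

\begin{definition}[Background flows]
A \emph{background flow} is a field $a\in Rb+\V$ that satisfies the spectral constraint
\begin{equation}\label{spec}
\|\nabla v\|^2+\int_\Omega v\otimes v:\nabla a\ge0\qquad\text{for all solenoidal }v\in C_c^\infty(\Omega;\R^2).
\end{equation}
\end{definition}

\begin{remark}
For $a\in Rb+\V$ and a balance parameter $\mu>0$, the background method \cite{FAW} bounds the mean of $\|\nabla u\|^2$ by
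\[
\sup_{v\in\V}\big(\|\nabla(a+v)\|^2+\mu\,\mathcal E_a(v)\big),
\]
where $\mathcal E_a(v)$ is the right-hand side of \eqref{en0}. The supremum can be finite only if the quadratic part is nonpositive, which implies \eqref{spec}. Taking $v=0$, we see that it is at least $\|\nabla a\|^2$. The next theorem therefore limits every bound of this kind.
\end{remark}

\begin{theorem}[Optimality of Hopf's rate for background flows]\label{t:back}
Consider either the problem of Section \ref{s:ex}, or that of Section \ref{s:in}. In the latter case assume that $u_*\cdot n$ is not the normal trace of a rigid motion $x\mapsto\xi+\alpha x^\perp$. Then there are $c,R_0>0$ such that, for $R\ge R_0$, every background flow satisfies
\[
\|\nabla a\|\ge\exp(cR).
\]
\end{theorem}

\begin{proof}
Put $X:=R+\|\nabla a\|$. The zero extension of $a-Rb$ has a stream function on $\R^2$. Hence $a=Rb_\infty+\nabla^\perp\varphi$ in $\Omega$, where $\nabla\varphi\in H^1(\R^2)$ and $\varphi-R\psi$ is locally constant on $\p\Omega$. By \eqref{hardy} and the Sobolev embedding,
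\begin{equation}\label{hol}
\|\nabla\varphi\|_{H^1(2B)}+[\varphi]_{C^{1/2}(2B)}\le CX .
\end{equation}

\emph{Step 1: the averaged strain.} Let $x\in\Omega$ with $d(x)>r$, and let $k$ be a unit vector. Let $v^1,v^2$ be the real and imaginary parts of $\nabla^\perp_{x'}\big(\eta(\xi)\ee^{ik\cdot\xi}\big)$, where $\xi=(x'-x)/r$. Then
\[
\sum_j\|\nabla v^j\|^2\le Cr^{-2},\qquad\sum_jv^j\otimes v^j=r^{-2}\big(\sigma\,k^\perp\otimes k^\perp+\nabla^\perp\eta\otimes\nabla^\perp\eta\big)(\xi).
\]
Since $\eta$ is radial, $\di(\nabla^\perp\eta\otimes\nabla^\perp\eta)$ is the gradient of a function supported in the unit disc. So the last tensor does not contribute to \eqref{spec}, and
\[
k^\perp\otimes k^\perp:\nabla(\sigma^{(r)}*a)(x)\ge-Cr^{-2}.
\]
As $k$ is arbitrary and $\di a=0$, the symmetric part of this gradient is bounded by $Cr^{-2}$. Equivalently,
\begin{equation}\label{strain}
|\sigma^{(r)}*\p_{12}\varphi|+|\sigma^{(r)}*(\p_{11}-\p_{22})\varphi|\le Cr^{-2}\qquad\text{in }\Omega\cap\{d>r\}.
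\end{equation}
Observe that every third derivative of $\varphi$ is a linear combination of first derivatives of $\p_{12}\varphi$ and $(\p_{11}-\p_{22})\varphi$.

\emph{Step 2: varying the scale.} For a function $f$ let
\[
\Phi_f(x,r):=\int f\big(x-r(\xi_1+\dots+\xi_4)\big)\prod_{i=1}^4\sigma(\xi_i)\,d\xi_i .
\]
A derivative of $\Phi_f$ of order $j\le3$ in $(x,r)$ is a linear combination of terms
\begin{equation}\label{terms}
\p^\gamma f*\sigma_1^{(r)}*\dots*\sigma_4^{(r)},\qquad|\gamma|=j,
\end{equation}
where each $\sigma_i$ is $\sigma$ times a monomial, and at least $4-j$ of them equal $\sigma$. For $f=\varphi$ and $j=3$, we use one factor $\sigma$ in \eqref{strain} and put the remaining derivative on another factor. This gives
\begin{equation}\label{third}
|\nabla^3_{x,r}\Phi_\varphi|\le Cr^{-3}\qquad\text{for }x\in\Omega,\ d(x)>4r .
\end{equation}

\emph{Step 3: from the interior to the wall.} Fix $r_0\le1/10$ so small that $d(x_0+5rn)=5r$ for $x_0\in\p\Omega$ and $r\le r_0$, and that $\Omega':=\Omega\cap B\cap\{d>2r_0\}$ is smooth and connected. By Step 1, the third derivatives and the trace-free Hessian of $\varphi*\sigma^{(r_0)}*\sigma^{(r_0)}$ are bounded by $C$ in $\Omega'$. So there is a polynomial $q$, equal to a multiple of $|x|^2$ plus an affine function, such that
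\[
\|(\varphi-q)*\sigma^{(r_0)}*\sigma^{(r_0)}\|_{C^2(\Omega')}\le C .
\]
Note that $\nabla^\perp q$ is a rigid motion, and that $|\nabla q|\le CX$ in $B$ by \eqref{hol}. In view of \eqref{terms},
\begin{equation}\label{start}
|\nabla^j_{x,r}\Phi_{\varphi-q}(x_0+5r_0n,r_0)|\le C,\qquad j=0,1,2,\quad x_0\in\p\Omega .
\end{equation}
Since $\Phi_q$ is a quadratic polynomial in $(x,r)$, estimate \eqref{third} also holds for $\Phi_{\varphi-q}$. Integrating it three times along the segment $r\mapsto(x_0+5rn,r)$, we obtain
\[
|\Phi_{\varphi-q}(x_0+5rn,r)|\le C\log(1/r),\qquad0<r\le r_0 .
\]
By \eqref{hol}, the quantity inside the modulus differs from $(\varphi-q)(x_0)$ by at most $CXr^{1/2}$. The choice $r=r_0X^{-2}$ yields
\begin{equation}\label{log}
\max_{\p\Omega}|\varphi-q|\le C(1+\log X).
\end{equation}

\emph{Step 4: conclusion.} Let $\Omega$ be bounded. The traces of the polynomials $q$ as above and the locally constant functions span a finite-dimensional subspace of $C(\p\Omega)$. By assumption, $\psi$ does not belong to it. So the left-hand side of \eqref{log} is at least $cR$, and the claim follows.

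Let $\Omega$ be exterior, and let $x_0$ be a point of $\p\Omega$ at which $x_2$ is maximal. Then \eqref{third} holds along the whole ray $(x_0+5re_2,r)$, $r>0$. Since $\nabla\varphi\in L^2$, the first and second derivatives of $\Phi_\varphi$ tend to zero as $r\to\infty$. Integrating from infinity, we find that they are bounded by $C$ at $r=r_0$. Comparing with \eqref{start}, we see that $\nabla q$ and $\nabla^2q$ are bounded by $C$ at one point of $B$, hence throughout $B$. Thus, by \eqref{log}, the oscillation of $\varphi$ on $\p\Omega$ is at most $C(1+\log X)$. On the other hand, $\varphi-Rx_2$ is constant on each component of $\p\Omega$, so this oscillation is at least $cR$.
\end{proof}

\begin{remark}
The assumption on $u_*$ excludes tangential data, for which polynomial bounds hold \cite{MW,Wang}. It is satisfied, for instance, if $u_*\cdot n\not\equiv0$ and some impermeable arc of the boundary is neither straight nor circular.
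\end{remark}

\appendix

\section{Proof of Lemma \ref{l:comm}}\label{a:comm}

The functions $w$ and $z$ are the difference and the sum of $\frac12(z\pm w)$. So it is enough to prove that
\begin{equation}\label{goal}
\int_0^\infty\!\!\int\frac{|\nabla\tilde\theta_r|\,|\tau_r(\theta)|}{z_r}\,dx\,\frac{dr}r\le C\|\nabla v\|\,\|z\|
\end{equation}
whenever $0\le\theta,\tilde\theta\le z$ and neither function vanishes identically.

\emph{Step 1: a square function.} Put
\[
J_r(\theta):=\frac{r^2|\nabla\Gamma^{(r)}*\theta|^2}{\Gamma^{(r)}*\theta}.
\]
Expressions of this type are familiar from the theory of weights \cite{FKP}. We claim that
\begin{equation}\label{sq}
\Big\|\int_0^\infty J_r(\theta)\,\frac{dr}r\Big\|\le C\|\theta\| ,
\end{equation}
and we give a Bellman function proof. Let $f\ge0$ be bounded and compactly supported, with $\|f\|=\|\theta\|$. Set
\[
U:=\ee^{s\Delta}\theta,\qquad W:=\ee^{s\Delta}(f+\theta),\qquad Q:=W/U\ge1,\qquad I(s):=|\nabla U|^2/U .
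\]
The substitution $s=r^2/2$ turns the integral in \eqref{sq} into $\int_0^\infty I(s)\,ds$. The Cauchy--Schwarz inequality gives $I(2s)\le\ee^{s\Delta}I(s)$. Hence
\[
\int f\int_0^\infty I\,ds\,dx\le2\int_0^\infty\!\!\int(\ee^{s\Delta}f)\,I\,dx\,ds\le2\int_0^\infty\!\!\int Q|\nabla U|^2\,dx\,ds .
\]
For $s>0$, the functions $U$ and $W$ have Gaussian decay, and the derivatives of their logarithms grow at most polynomially. We may therefore integrate by parts:
\begin{align*}
\frac d{ds}\int U^{1/2}W^{3/2}&=\int\Big(\frac14Q^{3/2}|\nabla U|^2-\frac32Q^{1/2}\nabla U\cdot\nabla W-\frac34Q^{-1/2}|\nabla W|^2\Big)\\
&\ge\frac18\int Q|\nabla U|^2-6\int|\nabla W|^2 .
\end{align*}
We have $0\le\int U^{1/2}W^{3/2}\le\|f+\theta\|^2$ and $\int_0^\infty\|\nabla W\|^2\,ds\le\frac12\|f+\theta\|^2$. Thus $\iint Q|\nabla U|^2\le C\|\theta\|^2$, and \eqref{sq} follows by duality.

\emph{Step 2: the affine part of the velocity.} In the spirit of \cite{CET}, we write the commutator in terms of increments:
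\[
\tau_r(\theta)(x)=\int\rho(\xi)\big(v(x-r\xi)-v_r(x)\big)\,\delta\theta(x,\xi)\,d\xi,\qquad\delta\theta(x,\xi):=\theta(x-r\xi)-\theta_r(x).
\]
Let
\[
\delta^2v(x,\xi):=v(x-r\xi)-v_r(x)+r(\xi\cdot\nabla)v_r(x),\qquad\tau_r'':=\int\rho\;\delta^2v\;\delta\theta\,d\xi,
\]
and $\tau_r':=\tau_r(\theta)-\tau_r''$. Since $\xi\Gamma=-\nabla\Gamma$ and $\xi\kappa=-\nabla((1+|\xi|)\kappa)$, we have $\xi\rho=-\kappa_1*\nabla\Gamma$, where $\kappa_j:=(2+|\xi|)^j\kappa$. Therefore
\[
\tau_r'=r^2\Big(\big(\kappa_1^{(r)}*\nabla\Gamma^{(r)}*\theta\big)\cdot\nabla\Big)v_r .
\]
As $\kappa_1^2=\kappa\kappa_2$, the Cauchy--Schwarz inequality yields
\[
r^2\big(\kappa_1^{(r)}*|\nabla\Gamma^{(r)}*\theta|\big)^2\le\theta_r\;\kappa_2^{(r)}*J_r(\theta)\le z_r\;\kappa_2^{(r)}*J_r(\theta).
\]
Because $\kappa\le\kappa_1$, we similarly have $r^2|\nabla\tilde\theta_r|^2\le z_r\;\kappa_2^{(r)}*J_r(\tilde\theta)$. Hence
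\[
\int\frac{|\nabla\tilde\theta_r|\,|\tau_r'|}{z_r}\le\int|\nabla v_r|\;\kappa_2^{(r)}*\big(J_r(\theta)+J_r(\tilde\theta)\big)\le C\int\mathcal M(|\nabla v|)\,\big(J_r(\theta)+J_r(\tilde\theta)\big),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. By its boundedness on $L^2$ and by \eqref{sq}, the contribution of $\tau_r'$ to \eqref{goal} is at most $C\|\nabla v\|\,\|z\|$.

\emph{Step 3: the remainder.} Since $|\nabla\rho|\le\rho$, we have $|\nabla\tilde\theta_r|\le z_r/r$. It remains to estimate $\int_0^\infty r^{-1}\|\tau_r''\|_1\,dr/r$. The function $\sqrt\rho$ belongs to the Schwartz class, and
\[
|\tau_r''(x)|\le\|\sqrt\rho\;\delta^2v(x,\cdot)\|_{H^{1/2}}\,\|\sqrt\rho\;\delta\theta(x,\cdot)\|_{H^{-1/2}}=:A_1(x,r)\,A_2(x,r).
\]
By Plancherel's theorem in $x$,
\[
\int A_1^2\,dx=C\int\mu_1(r\zeta)|\hat v(\zeta)|^2\,d\zeta,\qquad\int A_2^2\,dx=C\int\mu_2(r\zeta)|\hat\theta(\zeta)|^2\,d\zeta,
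\]
where, with the norms taken in the variable $\xi$,
\begin{align*}
\mu_1(\zeta)&:=\big\|\sqrt\rho\,\big(\ee^{-i\zeta\cdot\xi}-\hat\rho(\zeta)(1-i\zeta\cdot\xi)\big)\big\|^2_{H^{1/2}}\le C\min\{|\zeta|^4,|\zeta|\},\\
\mu_2(\zeta)&:=\big\|\sqrt\rho\,\big(\ee^{-i\zeta\cdot\xi}-\hat\rho(\zeta)\big)\big\|^2_{H^{-1/2}}\le C\min\{|\zeta|^2,|\zeta|^{-1}\}.
\end{align*}
For $|\zeta|\le1$, these bounds follow from Taylor's formula and $\hat\rho(\zeta)=1+O(|\zeta|^2)$. For $|\zeta|\ge1$, they follow from the rapid decay of $\hat\rho$ and from $\|\sqrt\rho\,\ee^{-i\zeta\cdot\xi}\|^2_{H^{\pm1/2}}\le C|\zeta|^{\pm1}$. Consequently,
\[
\int_0^\infty r^{-2}\mu_1(r\zeta)\,\frac{dr}r\le C|\zeta|^2,\qquad\int_0^\infty\mu_2(r\zeta)\,\frac{dr}r\le C .
\]
The Cauchy--Schwarz inequality in $(x,r)$ now gives $\int_0^\infty r^{-1}\|\tau_r''\|_1\,dr/r\le C\|\nabla v\|\,\|\theta\|$, which completes the proof of \eqref{goal}.\qed

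\section{Some open problems}\label{a:open}

\begin{openproblem}
Can the right-hand side of \eqref{main} be replaced by a power of $R$? A mean drag coefficient bounded independently of the Reynolds number would correspond to $CR^3$. Within our scheme, a polynomial bound would require a negative power of $\La$ in place of $\ell^{-2}$ in \eqref{prod}.
\end{openproblem}

\begin{openproblem}
Can Hopf's bound be improved in three dimensions, for instance for the flow past a ball? Our proof relies on the transport of a scalar vorticity, and it gives no information in the presence of vortex stretching.
\end{openproblem}

\end{document}
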